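\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\nuc}{\nu_{\mathrm{crit}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\title{Failure of the Bochner--Riesz conjecture for twisted Laplacians and on stratified Lie groups:\\ an approach via twisted Weyl tuples and transference}
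\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Euclidean formula for the critical index of Bochner--Riesz means survives neither a constant magnetic field nor a non-abelian group law. Specifically, it fails for every twisted Laplacian with non-zero field on $\R^n$, $n\geq3$. This disproves the Bochner--Riesz conjecture for special Hermite expansions on $\C^m$ for all $m\geq2$, the case $m=1$ being known to be true. The formula also fails for every sub-Laplacian on every non-abelian stratified Lie group; on the first Heisenberg group it fails for $\frac52<p<4$. If the group has the Engel group as a quotient, the critical index is positive for every $p\neq2$. Our approach uses the transference between nilpotent groups and twisted Weyl tuples as a source of necessary conditions, together with explicit focusing quasimodes.
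\end{abstract}

\section{Introduction}

The spectral theorem expands any square integrable function along the spectrum of a positive self-adjoint operator $L$. On $L^p$ with $p\neq2$, this expansion usually has to be smoothed before it converges. The smoothing required is measured by the Bochner--Riesz means $\sigma_R^\nu(L)=(1-L/R)_+^\nu$ and by the critical index
\[
\nuc(L,p)=\inf\Big\{\nu\geq0:\ \sup_{R>0}\norm{\sigma_R^\nu(L)}_{L^p\to L^p}<\infty\Big\}.
\]
Throughout the paper we let $1<p<\infty$ and write $s=\big|\frac1p-\frac12\big|$. For the Laplacian on $\R^d$, the Bochner--Riesz conjecture predicts that
\begin{equation}\label{euclid}
\nuc(L,p)=\max\big\{ds-\tfrac12,\,0\big\}.
\end{equation}
This is a theorem if $d=2$ \cite{CS72}, and a proof for $d=3$ was announced recently \cite{OAI26}. The deepest part of the prediction is that the index vanishes on the whole interval $s\leq\frac1{2d}$.

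There are two closely related families of non-Euclidean operators for which the known sharp results agree with \eqref{euclid}. In this paper we prove that the formula is nevertheless false for both.

\paragraph{Twisted Laplacians}
Given a real skew-symmetric $n\times n$ matrix $\Theta$, the twisted Laplacian on $\R^n$ is
\begin{equation}\label{twisted}
L_\Theta=\sum_{j=1}^n\big(-i\partial_j-\tfrac12(\Theta y)_j\big)^2 .
\end{equation}
It is the Hamiltonian of a particle in a constant magnetic field. When $n=2m$ and $\Theta^2=-I$, it is the special Hermite operator on $\C^m$, whose Bochner--Riesz means are studied in \cite{Tha93}. For this operator, \eqref{euclid} has been conjectured with $d=n$, see \cite{LR22,JLR}. The inequality $\geq$ follows by transplantation \cite{KST82}. Equality is known in the Stein--Tomas range $s>\frac1{n+1}$ \cite{SZ98,KR07}, and a local variant is known in a larger range \cite{LR22}. Jeong, Lee and Ryu \cite{JLR} proved the full conjecture for $n=2$. For the Hermite operator, by contrast, Lee and Ryu \cite{LR22} disproved the analogous prediction.

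We show in Theorem \ref{thm-twisted} that the case $n=2$ is an exception. \emph{If $n\geq3$ and $\Theta\neq0$, then $\nuc(L_\Theta,p)>0$ as soon as $s>\frac1{2n+2}$.} For the special Hermite operator on $\C^m$, $m\geq2$, we obtain
\begin{equation}\label{intro-hermite}
\nuc(L_\Theta,p)\geq\tfrac1{12}\big((2m+1)s-\tfrac12\big).
\end{equation}
So the conjecture is false in all the dimensions in which it was open.

\paragraph{Sub-Laplacians on stratified groups}
Let $\LL$ be a sub-Laplacian on a stratified Lie group $G$ of topological dimension $d$, homogeneous dimension $Q$ and rank $r$. M\"uller and Stein \cite{MS94} and Hebisch \cite{Heb93} discovered that multiplier theorems on Heisenberg groups are governed by $d$ rather than by $Q$. Necessary conditions of Euclidean type, also in terms of $d$, were proved in \cite{MM16} for step two and in \cite{MMN23} in general. Sufficient conditions that are sharp for a given $p$, with $p$ not too close to $2$, were obtained by Niedorf \cite{Nie22,Nie24} for groups of Heisenberg type and M\'etivier groups. On the Heisenberg groups themselves the usual restriction argument is unavailable \cite{Mul90}, and the first results of this kind are due to M\"uller, Niedorf, Seeger and Stovall \cite{MNSS26}. It is then natural to ask whether \eqref{euclid} holds for all $p$.

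The answer is negative for every non-abelian $G$. We prove in Theorem \ref{thm-groups} that
\begin{equation}\label{intro-groups}
\nuc(\LL,p)\geq\tfrac13\big((3d-2r)s-\tfrac12\big),
\end{equation}
which contradicts \eqref{euclid} whenever $\frac1{2(3d-2r)}<s<\frac1{2r}$. In step two, \eqref{euclid} remains false if $d$ is replaced by $Q$. Transference shows that the gap can be much wider. For a generic sub-Laplacian on the Heisenberg group of dimension $2m+1$, the index is already positive for $s>\frac1{2m^2+2}$ (Corollary \ref{cor-transfer}). If $G$ has the Engel group as a quotient, then
\begin{equation}\label{intro-engel}
\nuc(\LL,p)\geq\tfrac s2
\end{equation}
by Theorem \ref{thm-engel}, so that the index vanishes only at $p=2$.

We do not claim that these lower bounds are optimal. The exact value of the index for $p$ near $2$ remains unknown.

\paragraph{Approach and structure of the paper}
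Our starting point is the method of Arhancet, Hagedorn, Kriegler and Portal \cite{AHKP}. They attach a projective representation to each $\Theta$-Weyl tuple and lift it to a 2-step nilpotent group. Multiplier estimates are proved for a universal tuple, whose sum of squares is $L_\Theta$ and whose complex time kernel is explicit, and are then transferred to other tuples. This produces sufficient conditions. We read the chain backwards. A sub-Laplacian behaves at least as badly as the sum of squares in any of its isometric representations on an $L^p$-space, and we are free to choose the representation.

After the preliminaries of Section \ref{sec-prelim}, we reduce the problem in Section \ref{sec-transference} to a resolvent estimate which can be tested on Schwartz functions, and we transfer this estimate in the manner of \cite{CW77,AHKP}. In Section \ref{sec-packets}, the complex time kernel gives exact wave packets for $L_\Theta$.

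In Section \ref{sec-twisted}, we add these packets with random signs, as in \cite{Fef71}, along trajectories which focus more strongly than straight lines can. That a Jacobian vanishing to high order destroys oscillatory integral estimates goes back to Bourgain \cite{Bou91}; see \cite{Sog99,GWZ24,DGGZ24} for developments in curved spaces. Our observation is that a constant magnetic field acts on neighbouring trajectories like a non-constant curvature. A Wronskian turns this into a Jacobian of high order.

Section \ref{sec-engel} is devoted to \eqref{intro-engel}. Here transference leads to the double-well operator of \cite{Mon95}, and we exploit the concentration of waves at an unstable equilibrium, a phenomenon studied in \cite{CP94}. Finally, we prove \eqref{intro-groups} in Section \ref{sec-groups} by a direct construction. As in \cite{MMN23}, it relies on a regular point of the sub-Riemannian exponential map. The new ingredient is a region on which many plane waves remain in phase.

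\section{Preliminaries}\label{sec-prelim}

\paragraph{Conventions}
By duality, $\nuc(L,p)$ is unchanged when $p$ is replaced by its conjugate exponent. In all proofs we therefore suppose that $2<p<\infty$, so that $s=\frac12-\frac1p$. The constants $c,C>0$ and those implicit in $\lesssim$ never depend on the asymptotic parameters $\lambda$ and $h$.

\paragraph{The universal $\Theta$-Weyl tuple}
Following \cite{AHKP}, a $\Theta$-Weyl tuple is a family $(A_1,\dots,A_n)$ such that the $iA_j$ generate bounded strongly continuous groups with $e^{itA_j}e^{it'A_k}=e^{i\Theta_{jk}tt'}e^{it'A_k}e^{itA_j}$. The universal tuple acts on $L^p(\R^n)$ by $A_j=\frac12(\Theta y)_j+i\partial_j$, so that $\sum_jA_j^2=L_\Theta$. Its projective representation satisfies
\begin{equation}\label{proj}
(e^{ix\cdot A}u)(y)=e^{\frac i2\la x,\Theta y\ra}u(y-x),\qquad
e^{ix\cdot A}e^{ix'\cdot A}=e^{\frac i2\la x,\Theta x'\ra}e^{i(x+x')\cdot A}.
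\end{equation}

\paragraph{The complex time kernel}
Choose an orthonormal basis in which $\Theta$ is block diagonal. For $\operatorname{Re}z>0$, the kernel $p_z=e^{-zL_\Theta}\delta_0$ is a product, see \cite{AHKP}. It has a factor
\[
\frac{b}{4\pi\sinh(bz)}\exp\Big(-\frac b4\coth(bz)\,(y_j^2+y_{j+1}^2)\Big)
\]
for each block with eigenvalues $\pm ib$, $b>0$, and a factor $(4\pi z)^{-1/2}e^{-y_j^2/4z}$ for each direction of $\ker\Theta$. Put $g_t=p_{1+it/2}$ for $t\in\R$. We will only use that
\begin{equation}\label{gt}
2i\partial_tg_t=L_\Theta g_t,\qquad g_t(y)=c_t\,e^{-\la Z_ty,y\ra},
\end{equation}
where $c_t\neq0$ and the symmetric matrix $Z_t$ depend smoothly on $t$, and $\operatorname{Re}Z_t$ is positive definite.

\paragraph{Stratified groups}
Let $G$ be a stratified group with Lie algebra $\g=\g_1\oplus\g_2\oplus\cdots$ and dilations $\delta_\rho$. Let $X_1,\dots,X_r$ be a basis of $\g_1$, viewed as left-invariant vector fields, and let $\LL=-\sum_jX_j^2$. An orthogonal change of this basis does not alter $\LL$. We identify $G$ with $\R^d$ through exponential coordinates in which $X_j(0)=\partial_j$ for $j\leq r$.

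Put $H(x,\xi)=\sum_j\la X_j(x),\xi\ra^2$. The Hamiltonian curve of $\frac12H$ issued from $(0,\xi)$ has position $\Exp(t\xi)$ at time $t$, where $\Exp\colon\R^d\to G$ is a real analytic map. We will use the following consequence of Agrachev's theorem on the density of smooth points \cite{Agr09}.

\begin{thm}\label{thm-agrachev}
The differential of $\Exp$ is invertible at some point of $\R^d$.
\end{thm}

\section{Resolvent estimates and transference}\label{sec-transference}

\begin{defi}
Let $P$ be a differential operator with polynomial coefficients on $\R^n$ and let $\nu\geq0$. We say that $P$ has property $(\mathrm R_\nu)$ with constant $C$ if
\begin{equation}\label{R}
\norm{u}_p\leq C\eps^{-1-\nu}\norm{(E^{-1}P-1-i\eps)u}_p,\qquad u\in\Sch(\R^n),\ E>0,\ 0<\eps\leq1.
\end{equation}
\end{defi}

\begin{lemma}\label{lem-resolvent}
Let $L$ be $L_\Theta$ or $\LL$. If $\sup_R\norm{\sigma_R^\nu(L)}_{L^p\to L^p}<\infty$, then $L$ has property $(\mathrm R_\nu)$.
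\end{lemma}

\begin{proof}
Let $z=1+i\eps$ and $x\geq0$. The function $R\mapsto\big(\frac{R-x}{R-z}\big)^{\nu+1}$ is a primitive of $(\nu+1)(x-z)(R-x)^\nu(R-z)^{-\nu-2}$ on $(x,\infty)$. Hence
\[
(x-z)^{-1}=(\nu+1)\int_0^\infty(R-x)_+^\nu(R-z)^{-\nu-2}\,dR.
\]
If $f=(E^{-1}L-z)u$, the spectral theorem gives, as a weak integral,
\[
u=(\nu+1)\int_0^\infty R^\nu(R-z)^{-\nu-2}\,\sigma^\nu_{RE}(L)f\,dR.
\]
We conclude since $\int_0^\infty R^\nu|R-z|^{-\nu-2}\,dR\lesssim\eps^{-1-\nu}$.
\end{proof}

The next result is the transference principle of \cite{CW77,AHKP}, in the form suited to \eqref{R}.

\begin{prop}\label{prop-transference}
Let $\pi$ be a representation of $G$ by isometries of $L^p(\R^n)$. Suppose that $(g,y)\mapsto(\pi(g)u)(y)$ is smooth for any $u\in\Sch(\R^n)$, and that $d\pi(X_j)=iA_j$ for some differential operators $A_j$ with polynomial coefficients. If $\LL$ has property $(\mathrm R_\nu)$, then so does $\sum_jA_j^2$, with the same constant.
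\end{prop}

\begin{proof}
Put $D=E^{-1}\LL-1-i\eps$ and $D_\pi=E^{-1}\sum_jA_j^2-1-i\eps$. Take $0\neq\beta\in C_c^\infty(G)$, let $\beta_\rho=\beta\circ\delta_{1/\rho}$, and set $U(g,y)=\beta_\rho(g)(\pi(g)u)(y)$. Since $X_j$ is left-invariant, we have $X_j(\pi(g)u)=\pi(g)iA_ju$. Consequently
\[
DU=\beta_\rho\,\pi(g)D_\pi u+E^{-1}\Big((\LL\beta_\rho)\,\pi(g)u-2i\sum_j(X_j\beta_\rho)\,\pi(g)A_ju\Big).
\]
Apply \eqref{R} to $U(\cdot,y)$, and take the $L^p$-norm in $y$. Each $\pi(g)$ is an isometry, and $\norm{X_j\beta_\rho}_p+\norm{\LL\beta_\rho}_p=O(\rho^{-1})\norm{\beta_\rho}_p$ as $\rho\to\infty$. So Fubini's theorem yields
\[
\norm{\beta_\rho}_p\norm{u}_p\leq C\eps^{-1-\nu}\norm{\beta_\rho}_p\big(\norm{D_\pi u}_p+O(\rho^{-1})\big).
\]
It remains to let $\rho\to\infty$.
\end{proof}

\begin{example}\label{ex-weyl}
Let $\mu\in\g_2^*$ and $\Theta_{jk}=\mu([X_j,X_k])$. Denote by $x$ and $w$ the components of $g\in G$ in the first two layers. By \eqref{proj}, the formula $\pi(g)=e^{i\mu(w)}e^{ix\cdot A}$ lifts the universal $\Theta$-Weyl tuple to a representation of $G$. Hence property $(\mathrm R_\nu)$ passes from $\LL$ to $L_\Theta$.
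\end{example}

\begin{example}\label{ex-engel}
The Engel algebra has a basis $X,Y,Z,W$ whose only non-zero brackets are $[X,Y]=Z$ and $[X,Z]=W$. Suppose that it is a graded quotient of $\g$. After an orthogonal change of basis, $X_3,\dots,X_r$ lie in the kernel of the quotient map, and the images $X,Y$ of $X_1,X_2$ satisfy $[Y,[X,Y]]=0$. They then generate a basis of the above form. For any $h>0$, the assignment
\[
X\mapsto\partial_y,\qquad Y\mapsto ih^{-1}(y^2-1),\qquad Z\mapsto 2ih^{-1}y,\qquad W\mapsto2ih^{-1}
\]
integrates to a representation on $L^p(\R)$ by translations and unimodular multiplications. Hence property $(\mathrm R_\nu)$ passes from $\LL$ to $-\partial_y^2+h^{-2}(y^2-1)^2$, with a constant independent of $h$.
\end{example}

\section{Wave packets for the universal $\Theta$-Weyl tuple}\label{sec-packets}

By a \emph{trajectory} we mean a curve $\gamma\colon\R\to\R^n$ with $\ddot\gamma=-\Theta\dot\gamma$ and $|\dot\gamma|=1$. Fix $t_1>0$ with $8t_1\norm{\Theta}\leq1$. Then any trajectory satisfies
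\begin{equation}\label{chord}
|\gamma(t)-\gamma(t')|\geq\tfrac12|t-t'|,\qquad t,t'\in[-2t_1,2t_1].
\end{equation}

\begin{lemma}\label{lem-packet}
For any large $\lambda$ and any trajectory $\gamma$, there exists $u_\gamma\in\Sch(\R^n)$ such that, with constants independent of $\gamma$,
\begin{align}
|u_\gamma(y)|&\geq c\lambda^{-1}\quad\text{if }\dist\big(y,\lambda\gamma([0,\tfrac{t_1}2])\big)\leq1,\label{packet-low}\\
|(L_\Theta-\lambda^2-i)u_\gamma(y)|&\leq C\int_{t_1\leq|t|\leq2t_1}e^{-c|y-\lambda\gamma(t)|^2}\,dt\quad\text{for all }y\in\R^n.\label{packet-up}
\end{align}
\end{lemma}

\begin{proof}
Put $x=\lambda\gamma(t)$, $\xi=\dot x+\frac12\Theta x$ and $w=y-x$, and define
\[
S(t,y)=\tfrac12\lambda^2t+\la\xi,y-\tfrac12x\ra,\qquad\Psi(t,y)=e^{iS(t,y)}g_t(w).
\]
Since $\dot\xi=-\frac12\Theta\dot x$ and $|\dot x|=\lambda$, we have
\begin{equation}\label{dtS}
\partial_tS=\tfrac12\la\dot x,\Theta w\ra .
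\end{equation}
Moreover, $\nabla_yS-\frac12\Theta y=\dot x-\frac12\Theta w$. Expanding the squares in \eqref{twisted}, we obtain
\[
e^{-iS}(L_\Theta-\lambda^2)\Psi=(L_\Theta g_t)(w)-2i\la\dot x,\nabla g_t(w)\ra-\la\dot x,\Theta w\ra g_t(w).
\]
By \eqref{gt} and \eqref{dtS}, the right-hand side equals $2ie^{-iS}\partial_t\Psi$. Thus $(L_\Theta-\lambda^2)\Psi=2i\partial_t\Psi$.

Choose $\alpha\in C_c^\infty((-2t_1,2t_1))$ equal to $1$ on $[-t_1,t_1]$, and let
\[
u_\gamma=\int_\R\alpha(t)e^{-t/2}\Psi(t,\cdot)\,dt.
\]
An integration by parts gives $(L_\Theta-\lambda^2-i)u_\gamma=-2i\int\alpha'(t)e^{-t/2}\Psi(t,\cdot)\,dt$, which implies \eqref{packet-up}.

Now let $y=\lambda\gamma(t_0)+w_0$ with $0\leq t_0\leq t_1/2$ and $|w_0|\leq1$, and put $v=\dot\gamma(t_0)$. We substitute $t=t_0+a/\lambda$ in the definition of $u_\gamma(y)$. By \eqref{chord}, we have $|w|\geq|a|/2-1$ on the support of $\alpha$, so the integrand is dominated by a fixed integrable function of $a$. For bounded $a$, we have $w=w_0-av+O(\lambda^{-1})$. By \eqref{dtS} and $\la v,\Theta v\ra=0$, we also have
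\[
S(t,y)-S(t_0,y)=\tfrac a2\la v,\Theta w_0\ra+O(\lambda^{-1}).
\]
Consequently, as $\lambda\to\infty$, uniformly in $\gamma$, $t_0$ and $w_0$,
\[
\lambda e^{-iS(t_0,y)}u_\gamma(y)=e^{-t_0/2}\int_\R e^{\frac i2a\la v,\Theta w_0\ra}g_{t_0}(w_0-av)\,da+o(1).
\]
The last integral is a complex Gaussian integral, so it does not vanish. It depends continuously on $(t_0,v,w_0)$, which ranges over a compact set. We deduce \eqref{packet-low}.
\end{proof}

\section{Bochner--Riesz means of twisted Laplacians}\label{sec-twisted}

A \emph{Jacobi field} along a trajectory $\gamma$ is a solution $Y$ of $\ddot Y=-\Theta\dot Y$ such that $\la\dot Y,\dot\gamma\ra=0$. We first show that focusing Jacobi fields obstruct the resolvent estimate.

\begin{prop}\label{prop-focus}
Let $Y_1,\dots,Y_{n-1}$ be Jacobi fields along a trajectory $\gamma$, and let $M(t)$ be the matrix with columns $\dot\gamma(t),Y_1(t),\dots,Y_{n-1}(t)$. Suppose that, for some $k,\ell\geq1$ and all small $t\neq0$, the matrix $M(t)$ is invertible and
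\[
|\det M(t)|\lesssim|t|^k,\qquad\norm{M(t)^{-1}}\lesssim|t|^{-\ell}.
\]
If $L_\Theta$ has property $(\mathrm R_\nu)$, then $\nu\geq\frac1{4\ell}\big((k+1)s-\frac12\big)$.
\end{prop}

\begin{proof}
We take $t_1$ so small that $M(t)$ is invertible for $0<|t|\leq2t_1$. For $\zeta\in\R^{n-1}$, let $\Gamma(\cdot,\zeta)$ be the trajectory which starts at $\gamma(0)+\sum_j\zeta_jY_j(0)$ in the direction of $\dot\gamma(0)+\sum_j\zeta_j\dot Y_j(0)$. Since $\dot Y_j(0)\perp\dot\gamma(0)$, the differential of $\Gamma$ at $(t,0)$ is $M(t)$. For large $\lambda$, put
\[
\rho=\lambda^{-1/2},\qquad\tau=\rho^{1/\ell},\qquad\Lambda=\{\zeta\in\lambda^{-1}\Z^{n-1}:|\zeta|\leq\rho\}.
\]
The cardinality of $\Lambda$ is $|\Lambda|\approx(\lambda\rho)^{n-1}$. Let $u_\zeta$ be the function associated with $\Gamma(\cdot,\zeta)$ by Lemma \ref{lem-packet}, and let $f_\zeta=(L_\Theta-\lambda^2-i)u_\zeta$.

\emph{Step 1: the sources have bounded overlap.} By the inverse function theorem, the set $\{t_1\leq|t|\leq2t_1,\ |\zeta|\leq\rho\}$ is covered by a bounded number of compact pieces on which $\Gamma$ is uniformly bi-Lipschitz. Fix $y$ and a piece, and let $(t^*,\zeta^*)$ minimise $|y-\lambda\Gamma|$ on this piece. There we have
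\[
|y-\lambda\Gamma(t,\zeta)|\geq\tfrac\lambda2|\Gamma(t,\zeta)-\Gamma(t^*,\zeta^*)|\gtrsim\lambda|t-t^*|+\lambda|\zeta-\zeta^*|.
\]
With \eqref{packet-up}, this gives $\sum_{\zeta\in\Lambda}|f_\zeta(y)|\lesssim\lambda^{-1}$. We also have $\norm{f_\zeta}_1\lesssim1$. Hence $\norm{\sum_\zeta|f_\zeta|}_p\lesssim\lambda^{-1+1/p}|\Lambda|^{1/p}$. Using \eqref{R} with $E=\lambda^2$ and $\eps=\lambda^{-2}$, we obtain for any signs $\epsilon_\zeta=\pm1$
\begin{equation}\label{step1}
\Big\|\sum_{\zeta\in\Lambda}\epsilon_\zeta u_\zeta\Big\|_p\lesssim\lambda^{2\nu-1+1/p}|\Lambda|^{1/p}.
\end{equation}

\emph{Step 2: the packets pass through a small set.} Let $\Omega$ be the closed $1$-neighbourhood of
\[
\{\lambda\Gamma(t,\zeta):\tau\leq t\leq2\tau,\ |\zeta|\leq\rho\}.
\]
Cover $[\tau,2\tau]$ by $O(\tau/\rho)$ intervals $[t',t'+\rho]$ with $t'\in[\tau,2\tau]$. For $t$ in such an interval and $|\zeta|\leq\rho$, Taylor's formula gives
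\[
\Gamma(t,\zeta)=\gamma(t')+M(t')(t-t',\zeta)+O(\rho^2).
\]
We have $\norm{M(t')^{-1}}\lesssim\tau^{-\ell}=\rho^{-1}$ and $\lambda^{-1}=\rho^2$. So the $\lambda^{-1}$-neighbourhood of these points is contained in $\gamma(t')+M(t')B(0,C\rho)$, whose measure is $O(\tau^k\rho^n)$. Summing over the intervals, we get
\begin{equation}\label{step2}
|\Omega|\lesssim\lambda^n\rho^{n-1}\tau^{k+1}\approx\lambda|\Lambda|\tau^{k+1}.
\end{equation}

\emph{Step 3: randomisation.} By \eqref{chord} and \eqref{packet-low}, each $u_\zeta$ has modulus at least $c\lambda^{-1}$ on a subset of $\Omega$ of measure $\gtrsim\lambda\tau$. Averaging over the signs, we find a choice for which
\[
\Big\|\sum_\zeta\epsilon_\zeta u_\zeta\Big\|_{L^2(\Omega)}^2\geq\sum_\zeta\norm{u_\zeta}^2_{L^2(\Omega)}\gtrsim|\Lambda|\tau\lambda^{-1}.
\]
H\"older's inequality, \eqref{step1} and \eqref{step2} now yield
\[
(|\Lambda|\tau\lambda^{-1})^{1/2}\lesssim(\lambda|\Lambda|\tau^{k+1})^s\,\lambda^{2\nu-1+1/p}|\Lambda|^{1/p}.
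\]
Since $s+\frac1p=\frac12$, this reduces to $\tau^{\frac12-(k+1)s}\lesssim\lambda^{2\nu}$. We conclude by recalling that $\tau=\lambda^{-1/(2\ell)}$ and letting $\lambda\to\infty$.
\end{proof}

The focusing will be produced by the following lemma.

\begin{lemma}\label{lem-wronskian}
Let $\kappa_1,\dots,\kappa_N$ be distinct real numbers. There exists an $N\times N$ matrix $W(t)$ which solves $\ddot W+\diag(\kappa_j)W=0$ and satisfies, for small $t\neq0$,
\[
|\det W(t)|\approx|t|^{N(N+1)/2},\qquad\norm{W(t)^{-1}}\lesssim|t|^{-(2N-1)}.
\]
\end{lemma}

\begin{proof}
Let $y_j(t)=\sum_{m\geq0}(-\kappa_j)^mt^{2m+1}/(2m+1)!$, so that $\ddot y_j+\kappa_jy_j=0$, and let $y=(y_1,\dots,y_N)^T$. The matrix $W$ with columns $y,y',\dots,y^{(N-1)}$ solves the equation. The Vandermonde matrix of the numbers $-\kappa_j$ is invertible. Hence there is a constant invertible matrix $B$ with $(By)_j=t^{2j-1}+O(t^{2N+1})$ for $1\leq j\leq N$. Put $P_l(x)=x(x-1)\cdots(x-l+1)$, with $P_0=1$. Then
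\[
t^l\,\partial_t^l(By)_j=t^{2j-1}\big(P_l(2j-1)+O(t^2)\big),\qquad0\leq l\leq N-1.
\]
In other words, $BW(t)=\diag(t^{2j-1})\,W_0(t)\,\diag(t^{-l})$, where $W_0(t)$ tends to the matrix $(P_l(2j-1))_{j,l}$. The latter is invertible, since $P_l$ has degree $l$. Both estimates follow, because $N^2-\frac{N(N-1)}2=\frac{N(N+1)}2$.
\end{proof}

\begin{defi}\label{def-k}
Let $\Theta\neq0$, and let $b^2=\beta_1=\beta_2\geq\beta_3\geq\dots\geq\beta_n\geq0$ be the eigenvalues of $-\Theta^2$. The \emph{curvatures} of $\Theta$ are the $n-1$ numbers $b^2,\frac14\beta_3,\dots,\frac14\beta_n$. Denote by $N_j$ the number of distinct values which occur at least $j$ times in this list, and put
\[
k(\Theta)=\sum_{j\geq1}\frac{N_j(N_j+1)}2,\qquad\ell(\Theta)=2N_1-1.
\]
\end{defi}

We can now prove the main result of this section.

\begin{thm}\label{thm-twisted}
Let $\Theta\neq0$. If $L_\Theta$ has property $(\mathrm R_\nu)$, then $\nu\geq\frac1{4\ell(\Theta)}\big((k(\Theta)+1)s-\frac12\big)$. Consequently
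\begin{equation}\label{twisted-bound}
\nuc(L_\Theta,p)\geq\frac1{4\ell(\Theta)}\Big((k(\Theta)+1)s-\frac12\Big).
\end{equation}
If $n\geq3$, then $k(\Theta)\geq n$, so \eqref{euclid} with $d=n$ is false whenever $\frac1{2n+2}<s\leq\frac1{2n}$.
\end{thm}

\begin{proof}
Let $V$ be a $\Theta$-invariant plane on which $\Theta^2=-b^2$, and let $\gamma$ be a trajectory in $V$. Put $e_1=\dot\gamma$ and $e_2=-b^{-1}\Theta e_1$. These vectors are orthonormal, with $\dot e_1=be_2$ and $\dot e_2=-be_1$.

Suppose that $\ddot y+b^2y=0$, and let $a$ be a primitive of $by$. The field $Y=ae_1+ye_2$ satisfies $\dot Y=(\dot y+ba)e_2$, and $\dot y+ba$ is constant. Since $\dot e_2=-\Theta e_2$, it is a Jacobi field. Next, if $y$ takes its values in $V^\perp$ and $\ddot y=\frac14\Theta^2y$, then $Y=e^{-t\Theta/2}y$ is also a Jacobi field.

Let $(v_3,\dots,v_n)$ be an orthonormal basis of $V^\perp$ with $-\Theta^2v_j=\beta_jv_j$, and put $e_j=e^{-t\Theta/2}v_j$. Let $K$ be the diagonal matrix of the curvatures. We have shown that for any square solution $W$ of $\ddot W+KW=0$, there are Jacobi fields for which
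\[
M(t)=\begin{pmatrix}1&*\\0&W(t)\end{pmatrix}
\]
in the moving orthonormal frame $(e_1,\dots,e_n)$, the entries $*$ being smooth.

Split the curvatures into groups of sizes $N_1,N_2,\dots$, each consisting of distinct values. Take for $W$ the direct sum of the matrices given by Lemma \ref{lem-wronskian}. Then Proposition \ref{prop-focus} applies with $k=k(\Theta)$ and $\ell=\ell(\Theta)$. With Lemma \ref{lem-resolvent}, we obtain \eqref{twisted-bound}.

Finally, if $n\geq3$ then $N_1\geq2$, because $b^2>\frac14\beta_3$. Hence $k(\Theta)\geq1+\sum_jN_j=n$.
\end{proof}

\begin{example}
For the special Hermite operator on $\C^m$ with $m\geq2$, the curvatures are $1$, once, and $\frac14$, with multiplicity $2m-2$. So $k(\Theta)=2m$ and $\ell(\Theta)=3$, which gives \eqref{intro-hermite}. For instance, on $\C^2$ the conjectured index at $p=\frac83$ is $0$, whereas $\nuc\geq\frac1{96}$. If $m=1$, there is a single curvature and $k(\Theta)=1$, in agreement with the positive result of \cite{JLR}.
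\end{example}

\begin{cor}\label{cor-transfer}
Let $G$ be a stratified group, let $0\neq\mu\in\g_2^*$, and put $\Theta_{jk}=\mu([X_j,X_k])$. Then $\nuc(\LL,p)$ is at least the right-hand side of \eqref{twisted-bound}. In particular, if $r=2m$ and $\Theta$ has $2m$ distinct eigenvalues, then
\[
\nuc(\LL,p)\geq\frac1{8m-4}\Big((m^2+1)s-\frac12\Big).
\]
\end{cor}

\begin{proof}
Combine Lemma \ref{lem-resolvent}, Example \ref{ex-weyl} and Theorem \ref{thm-twisted}. In the particular case, the first curvature is simple and the other $m-1$ values are double. Thus $N_1=m$ and $N_2=m-1$, so that $k(\Theta)=m^2$ and $\ell(\Theta)=2m-1$.
\end{proof}

\section{Groups with an Engel quotient}\label{sec-engel}

The next theorem applies to all free nilpotent groups of step at least three, and to all stratified groups of rank two and step at least three.

\begin{thm}\label{thm-engel}
If the Engel algebra is a graded quotient of $\g$, then $\nuc(\LL,p)\geq\frac s2$ for any sub-Laplacian $\LL$ on $G$ and any $1<p<\infty$.
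\end{thm}

\begin{proof}
Suppose that the means of order $\nu$ are uniformly bounded on $L^p(G)$. Put $q(y)=y\sqrt{2-y^2}$, so that $(y^2-1)^2-1=-q^2$ on $[-1,1]$. By Lemma \ref{lem-resolvent} and Example \ref{ex-engel} with $E=h^{-2}$, we have
\begin{equation}\label{well}
\norm{u}_p\lesssim\eps^{-1-\nu}\norm{h^2u''+(q^2+i\eps)u}_p,\qquad u\in C_c^\infty((-1,1)).
\end{equation}
Let $h$ be small and $\eps=h/\log(1/h)$. Let $\psi$ be the even solution of $h^2\psi''+(q^2+i\eps)\psi=0$ with $\psi(0)=1$. In the variable $h^{-1/2}y$, this equation has bounded coefficients on $[-1,1]$. Hence
\begin{equation}\label{centre}
|\psi(y)|\geq\tfrac12\ \text{ if }|y|\leq ch^{1/2},\qquad|\psi(h^{1/2})|+h^{1/2}|\psi'(h^{1/2})|\lesssim1.
\end{equation}

On $[h^{1/2},1]$, we make the Liouville substitution $\psi=q^{-1/2}\omega(x)$ with $dx=h^{-1}q\,dy$. It gives
\[
\frac{d^2\omega}{dx^2}+(1+V)\omega=0,\qquad V=\frac{i\eps}{q^2}+h^2q^{-3/2}(q^{-1/2})''.
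\]
Since $q(y)/y$ is smooth and positive on $[0,1]$, we have
\[
\int|V|\,dx\lesssim\int_{h^{1/2}}^1\Big(\frac\eps{hy}+\frac h{y^3}\Big)dy\lesssim1.
\]
By \eqref{centre}, the quantity $|\omega|+|d\omega/dx|$ is $O(h^{1/4})$ at $y=h^{1/2}$. Gronwall's inequality, applied to $|\omega|^2+|d\omega/dx|^2$, propagates this bound to the whole interval. Therefore $|\psi|+h|\psi'|\lesssim h^{1/4}$ for $\frac12\leq|y|\leq1$.

Let $u=\chi\psi$, where $\chi\in C_c^\infty((-1,1))$ equals $1$ on $[-\frac12,\frac12]$. Then
\[
h^2u''+(q^2+i\eps)u=h^2(2\chi'\psi'+\chi''\psi)=O(h^{5/4}),
\]
while $\norm u_p\gtrsim h^{1/(2p)}$ by \eqref{centre}. So \eqref{well} gives $h^{1/(2p)}\lesssim h^{1/4-\nu}\log^{1+\nu}(1/h)$. Letting $h\to0$, we obtain $\nu\geq\frac14-\frac1{2p}=\frac s2$.
\end{proof}

\section{Bochner--Riesz means on arbitrary stratified groups}\label{sec-groups}

In this section $G$ is any non-abelian stratified group, so that $2\leq r<d$. We write points as $x=(x_1,y)$, where $y=(y',y'')\in\R^{r-1}\times\R^{d-r}$. Frequencies $\theta=(\theta',\theta'')\in\R^{d-1}$ are split in the same way.

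\paragraph{A family of phases}
By Theorem \ref{thm-agrachev} and analyticity, the regular points of $\Exp$ are dense. So there is $\xi^0$ with $H(0,\xi^0)=1$ such that the analytic function $t\mapsto\det d\Exp(t\xi^0)$ is not identically zero. It therefore does not vanish for $0<|t|<t_0$, for some $t_0>0$. After an orthogonal change of the basis of $\g_1$, we have $\xi^0=\xi(\theta_0)$, where
\[
\xi(\theta)=\big(\sqrt{1-|\theta'|^2},\theta',\theta''\big),\qquad\theta_0=(0,\theta_0'').
\]
The hyperplane $\{x_1=0\}$ is non-characteristic at $(0,\xi^0)$. By Hamilton--Jacobi theory, there is a smooth real function $\phi$ on a neighbourhood $U\times B$ of $(0,\theta_0)$ such that
\begin{equation}\label{eikonal}
\sum_j(X_j\phi)^2=1,\qquad\phi((0,y),\theta)=\la y,\theta\ra,\qquad\partial_x\phi(0,\theta)=\xi(\theta).
\end{equation}
Put $T_\theta=\sum_j(X_j\phi)X_j$, and denote by $\Gamma_\theta(t,y)$ its integral curve starting at $(0,y)$. Then $\Gamma_\theta(t,0)=\Exp(t\xi(\theta))$. Shrinking $U$ and $B$, we may assume that, uniformly in $\theta\in B$, the pair $(t,y)$ is a system of coordinates on $U$ with $|t|<t_0$, and so is $(x_1,\partial_\theta\phi)$. Differentiating \eqref{eikonal} in $\theta$ gives $T_\theta(\partial_\theta\phi)=0$. Hence
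\begin{equation}\label{invariant}
\partial_\theta\phi(\Gamma_\theta(t,y),\theta)=y.
\end{equation}

\begin{lemma}\label{lem-hessian}
If $x\in U\setminus\{0\}$ and $\partial_\theta\phi(x,\theta_0)=0$, then $\partial^2_\theta\phi(x,\theta_0)$ is invertible.
\end{lemma}

\begin{proof}
By \eqref{invariant}, we have $x=\Exp(t\xi^0)$ with $0<|t|<t_0$. Differentiating \eqref{invariant} in $\theta$ at $y=0$ gives
\[
\partial_\theta^2\phi=-(\partial_x\partial_\theta\phi)\,\partial_\theta\Gamma_\theta(t,0).
\]
The kernel of $\partial_x\partial_\theta\phi$ is spanned by $T_\theta=\partial_t\Gamma_\theta$. The map $(t,\theta)\mapsto\Exp(t\xi(\theta))$ is a local diffeomorphism at $(t,\theta_0)$. So the $d-1$ columns of $\partial_\theta\Gamma_\theta(t,0)$ span a complement of this kernel, and the product is invertible.
\end{proof}

The next lemma is the key point. The frequency $\theta''$ ranges over a set of unit size, and yet the corresponding waves stay in phase, up to $\tau^3$, during a time $\tau$.

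\begin{lemma}\label{lem-coherence}
There exists $c>0$ with the following property. For small $\tau>0$, let
\[
\Omega_\tau=\big\{\Gamma_{\theta_0}(t,y):|t|\leq c\tau,\ |y'|\leq c\tau^2,\ |y''|\leq c\tau^3\big\}.
\]
Then $|\phi(x,\theta)-\phi(x,\theta_0)|\leq\tau^3$ for any $x\in\Omega_\tau$ and any $\theta\in B$ with $|\theta'|\leq\tau$.
\end{lemma}

\begin{proof}
Let $\Phi=\phi(\cdot,\theta)-\phi(\cdot,\theta_0)$. Subtracting the two eikonal equations, we obtain
\[
T_{\theta_0}\Phi=-\tfrac12\sum_j(X_j\Phi)^2.
\]
The numbers $X_j\Phi(0)$ are the first $r$ coordinates of $\xi(\theta)-\xi(\theta_0)$. They do not depend on $\theta''$ and are $O(\tau)$. Since $|x|\lesssim\tau$ on $\Omega_\tau$, we get $T_{\theta_0}\Phi=O(\tau^2)$ there, uniformly in $c\leq1$. Moreover,
\[
\Phi(0,y)=\la y',\theta'\ra+\la y'',\theta''-\theta_0''\ra=O(c\tau^3).
\]
Integrating along $T_{\theta_0}$ gives $|\Phi|\leq Cc\tau^3$ on $\Omega_\tau$, with $C$ independent of $c$. It suffices to choose $c$ small.
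\end{proof}

We are now in a position to prove \eqref{intro-groups}.

\begin{thm}\label{thm-groups}
Let $\LL$ be a sub-Laplacian on a non-abelian stratified group of dimension $d$ and rank $r$. For any $1<p<\infty$, we have
\[
\nuc(\LL,p)\geq\tfrac13\big((3d-2r)s-\tfrac12\big).
\]
In particular, \eqref{euclid} is false whenever $\frac1{2(3d-2r)}<s<\frac1{2r}$.
\end{thm}

\begin{proof}
By Lemma \ref{lem-resolvent}, we may suppose that $\LL$ has property $(\mathrm R_\nu)$. Let $h=\tau^3$ be small and put $D=h^2\LL-1-ih$.

\emph{Step 1: a quasimode.} By \eqref{eikonal}, we have for any smooth function $a$
\[
D(ae^{i\phi/h})=e^{i\phi/h}\big(-ih\mathcal Ta+h^2\LL a\big),\qquad\mathcal T=2T_\theta+1-\LL\phi.
\]
Shrinking $U$ if necessary, we solve $\mathcal Ta_0=0$ and $\mathcal Ta_{m+1}=-i\LL a_m$ for $m<d$ along the curves of $T_\theta$. The initial values on $\{x_1=0\}$ are $a_0=1$ and $a_{m+1}=0$. Then $a=\sum_{m=0}^dh^ma_m$ satisfies $D(ae^{i\phi/h})=O(h^{d+2})$.

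Fix $\chi\in C_c^\infty(U)$ equal to $1$ near $0$, and let $K$ be the support of $d\chi$. By Lemma \ref{lem-hessian} and compactness, there is a ball $B'\Subset B$ centred at $\theta_0$ with the following property. For each $x\in K$, the map $\theta\mapsto\partial_\theta\phi(x,\theta)$ is either bounded away from $0$ on $B'$ or bi-Lipschitz on $B'$, with uniform constants. Choose a smooth function $\beta\geq0$, $\beta\not\equiv0$, with sufficiently small support around $0$. Put $\beta_\tau(\theta)=\beta(\theta'/\tau,\theta''-\theta_0'')$, which is then supported in $B'\cap\{|\theta'|\leq\tau\}$, and define
\[
u(x)=\chi(x)\int e^{i\phi(x,\theta)/h}a(x,\theta)\beta_\tau(\theta)\,d\theta.
\]

\emph{Step 2: the size of $u$.} On $\Omega_\tau$ we have $\chi=1$ and $a=1+O(\tau)$. By Lemma \ref{lem-coherence}, the phase $\phi/h$ differs from its value at $\theta_0$ by at most $1$ on the support of $\beta_\tau$. Hence $|u|\gtrsim\int\beta_\tau\approx\tau^{r-1}$ on $\Omega_\tau$. Since $|\Omega_\tau|\approx\tau^{1+2(r-1)+3(d-r)}$, we get
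\begin{equation}\label{u-low}
\norm u_p\gtrsim\tau^{r-1+(3d-r-1)/p}.
\end{equation}

\emph{Step 3: the size of $Du$.} We have $Du=hf+O(h^{d+2})$ on $\supp\chi$, where the commutator with $\chi$ contributes
\[
f(x)=\int e^{i\phi(x,\theta)/h}b(x,\theta,h)\beta_\tau(\theta)\,d\theta.
\]
Here $b$ vanishes for $x\notin K$, and its derivatives in $\theta$ are bounded uniformly in $h$. Since $\tau\geq h^{1/2}$, we have $|\partial_\theta^\alpha(b\beta_\tau)|\lesssim h^{-|\alpha|/2}$. The operator
\[
\big(1+h^{-1}|\partial_\theta\phi|^2\big)^{-1}\big(1-i\la\partial_\theta\phi,\partial_\theta\ra\big)
\]
fixes $e^{i\phi/h}$. Integrating by parts $d$ times with it, we obtain
\[
|f(x)|\lesssim1_K(x)\int_{\supp\beta_\tau}\big(1+h^{-1/2}|\partial_\theta\phi(x,\theta)|\big)^{-d}\,d\theta.
\]
By the choice of $B'$, this gives $\norm f_\infty\lesssim h^{(d-1)/2}$. Integrating first in $x$, in the coordinates $(x_1,\partial_\theta\phi)$, it also gives $\norm f_1\lesssim h^{(d-1)/2}\tau^{r-1}$. Therefore
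\begin{equation}\label{Du-up}
\norm{Du}_p\lesssim h^{1+(d-1)/2}\tau^{(r-1)/p}.
\end{equation}

\emph{Step 4: conclusion.} We insert \eqref{u-low} and \eqref{Du-up} in \eqref{R}, with $E=h^{-2}$ and $\eps=h$. This yields
\[
\tau^{r-1+(3d-r-1)/p}\lesssim\tau^{-3\nu+3(d-1)/2+(r-1)/p}.
\]
Letting $\tau\to0$, we find $3\nu\geq(3d-2r)\big(\frac12-\frac1p\big)-\frac12$, as claimed. The resulting lower bound is positive if $s>\frac1{2(3d-2r)}$, and it exceeds $ds-\frac12$ if $s<\frac1{2r}$.
\end{proof}

\begin{example}
On the Heisenberg group of dimension $2m+1$, we have $3d-2r=2m+3$, which is the exponent governing the contraction of volumes along geodesics in \cite{Jui09}. For $p>2$, the Euclidean formula fails when
\[
2+\frac1{m+1}<p<2+\frac2{2m-1}.
\]
For $m=1$ this is the range $\frac52<p<4$. At $p=3$, the index is at least $\frac19$ instead of $0$.
\end{example}

\begin{remark}
In step two we have $3d-2r=Q+\dim\g_2>Q$. So the index is positive at $s=\frac1{2Q}$, and \eqref{euclid} cannot be repaired by using the homogeneous dimension. In the situation of Theorem \ref{thm-engel}, it cannot be repaired by any choice of dimension.
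\end{remark}

\begin{remark}
The functions $\sigma_R^\nu$ satisfy H\"ormander's $L^2$-Sobolev condition of order $\alpha>\frac12$, uniformly in $R$, as soon as $\nu>\alpha-\frac12$; see \cite{AHKP}. A H\"ormander functional calculus of order $\alpha$ on $L^p$ therefore forces $\alpha\geq\nuc+\frac12$. Hence each of our theorems also gives a necessary condition for $p$-specific spectral multiplier theorems.
\end{remark}

\end{document}
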